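\documentclass[12pt]{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath}
\parskip\medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Theorem}{Main Result}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\def\<{\langle}
\def\>{\rangle}
\newcommand{\proof}{\emph{Proof.~}}
\def\qed{{\hfill\hphantom{.}\nobreak\hfill$\Box$}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\pr}{proj}
\DeclareMathOperator{\CR}{cr}

\begin{document}

\title{\bf Affine buildings and symmetric spaces defined by convergence groups of generalized polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove a convergence group theorem in rank two. Suppose that an infinite compact generalized $n$-gon,
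$n\ge3$, admits a convergence group which fixes no point or line and is cocompact on frames. Then
$n\in\{3,4,6\}$, the polygon is the building at infinity of a symmetric space or of a locally finite affine
building, and the group acts on that space isometrically and cocompactly. This characterizes the uniform
lattices of irreducible rank two spaces, the exotic ones included, by incidence and topology alone. No metric,
measure or smooth structure is assumed. The main step is to derive the weighted sum axiom of polygons with
valuation, together with its weights, from the dynamics.
\end{abstract}

\section{Introduction}
By the work of Jacques Tits \cite{Tit74}, the thick irreducible spherical buildings of rank at least 3 all have
an algebraic origin. If such a building is infinite and carries a compact topology, then it is the building at
infinity of a symmetric space or of a locally finite affine building \cite{BS,GKVW}. The buildings of rank 2,
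the generalized polygons, behave differently in two ways. There are many compact polygons that bound no such
space, for instance the Moulton planes. There are also \emph{exotic} two-dimensional affine buildings, whose
polygons at infinity are not Moufang, and which nevertheless admit uniform lattices, see \cite{BCL}. So in rank
2 one has to ask how to recognize the polygons at infinity, and the lattices acting on them.

Three kinds of answers are known. Hendrik Van Maldeghem introduced valuations on generalized polygons
\cite{Mal89}. Koen Struyve and he showed that a two-dimensional $\R$-building induces a valuation with weights
$|\sin(i\pi/n)|$ \cite{SM1}, and completed the proof that every discrete valuation comes from an affine
building \cite{SM2}. Secondly, Bernhard Leeb \cite{Leeb} proved that a proper geodesically complete CAT(0) space
whose Tits boundary is a thick irreducible building of rank at least 2 is a symmetric space or an affine
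building. Thirdly, a compact polygon with sufficiently many automorphisms is Moufang \cite{BS,GKK,Radu}. The
first two answers start from metric data. The third needs a non-discrete group and does not see the exotic
buildings.

In rank 1 there is an answer with neither restriction, based on the convergence groups of Gehring and Martin
\cite{GM}. A discrete convergence group of the circle that is cocompact on triples is a uniform lattice of the
hyperbolic plane \cite{Tuk,Gab,CJ}. The same statement for the 2-sphere is Cannon's conjecture, a proof of which
was recently announced \cite{OAI}. On arbitrary perfect compact spaces one obtains all non-elementary hyperbolic
groups \cite{Bow}, so in general there is no rigidity.

In this paper we prove the corresponding theorem in rank 2. Here the rigidity is complete: there is no
hypothesis on the topological type of the polygon, and the restriction $n\in\{3,4,6\}$ is part of the
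conclusion. We first show that all projectivities are limits of group elements, which turns each pencil into the
boundary of a space of rank 1. We then tie the pencils together by the axiom (U4) of \cite{SM1}. If the spaces
of rank 1 are trees, an explicit formula produces a discrete valuation. If they are symmetric spaces, the same
axiom produces a finite-dimensional linear representation, and the polygon turns out to be flag-transitive.

Several ideas are borrowed. Our notion of convergence is modelled on the quasi-projective transformations of
Furstenberg \cite{Fur}; compare \cite{KLP}. Obtaining holonomy maps as limits of return maps goes back to Brin
\cite{Brin}. When the space is given, the action of the projectivity group on a space of rank 1 is central in
\cite{Leeb,KW,BCL}, and the cross ratios at infinity are studied in \cite{Bey}. Nicolas Radu \cite{Radu} already
applied the classification of transitive convergence groups \cite{CD} to pencils, in order to characterize the
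Moufang property.

\section{Preliminaries and Main Results}
\subsection{Generalized polygons}
Let $n\ge3$ and put $\theta=\pi/n$. A \emph{generalized $n$-gon} $\Delta$ is a bipartite graph of diameter $n$
and girth $2n$, all of whose valencies are at least 3. Its vertices are called \emph{elements}. They form a set
$V=V_1\cup V_2$ with two \emph{types}, points and lines. The edges are called \emph{flags} and the $2n$-cycles
\emph{apartments}. The neighbours of $x$ form the \emph{pencil} $\Delta(x)$. Paths do not backtrack, and $\delta$
denotes the graph distance. Elements at distance $n$ are \emph{opposite}, and two flags are opposite if their
elements are opposite in pairs. If $0<\delta(x,y)<n$, then $\pr_xy$ is the neighbour of $x$ on the shortest path
to $y$.

Let $x$ and $y$ be opposite. Each $a\in\Delta(x)$ lies on a unique path of length $n$ from $x$ to $y$, called a
\emph{root}. The map $\pi_{xy}:\Delta(x)\to\Delta(y):a\mapsto\pr_ya$ is a \emph{perspectivity}. A composition of
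perspectivities is a \emph{projectivity}, which is \emph{even} or \emph{odd} according to the number of factors.
We compose from right to left. The following facts are standard, see \cite[Chapter 1]{Mal98}.
\begin{itemize}
\item[(P1)] Two elements of the same type have a common opposite. A path of length $n+1$ lies in a unique
apartment. Each apartment contains an opposite of any given element or flag.
\item[(P2)] The even projectivities of a pencil to itself form a 2-transitive group.
\end{itemize}

We call $\Delta$ \emph{compact} if $V_1$ and $V_2$ are compact metrizable spaces and the set of flags is closed.
Then opposition is an open relation, shortest paths of a given length less than $n$ depend continuously on their
ends, and $\pi_{xy}(a)$ is continuous in $(x,y,a)$. So the pencils form a locally trivial bundle. In particular,
if $x^k\to x$, then each path starting in $x$ is a limit of paths starting in $x^k$. \emph{Automorphisms} are
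continuous and preserve types.

\begin{lemma}\label{small}
Let $\Delta$ be infinite and compact.
\begin{itemize}
\item[$(i)$] No pencil has an isolated point.
\item[$(ii)$] Let $C$ be a flag and $\eta>0$. Each flag sufficiently close to $C$ is joined to $C$ by a gallery
of $2n$ steps in which consecutive flags are $\eta$-close.
\end{itemize}
\end{lemma}
\proof $(i)$ Some pencil $\Delta(x)$ is infinite, and hence perfect by (P2). By (P1) we may assume that $n$ is
even, and it suffices to find one non-isolated point in a pencil of the other type. Let $y$ be opposite $x$ and
$a\in\Delta(x)$. Choose a neighbour $y'\ne y$ of $\pi_{xy}a$ opposite $x$, and a neighbour $z\ne\pi_{xy}a$ of $y$.
For $c\in\Delta(x)$ near $a$, put $f(c)=\pi_{cz}(\pr_cy')\in\Delta(z)$. Then $f(c)=y$ if and only if
$\pr_cy'=\pr_cy$, that is, if and only if $c=a$. So $y$ is not isolated in $\Delta(z)$.

$(ii)$ By $(i)$ there is a minimal gallery with arbitrarily small steps from $C$ to an opposite flag $D$. The
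minimal gallery of the same type from $C'$ to $D$ tends to it as $C'\to C$. \qed

\subsection{Convergence groups}
A sequence $(g_k)$ of automorphisms of a compact polygon \emph{converges} if one of the following holds.
\begin{itemize}
\item[(C0)] It converges uniformly to an automorphism.
\item[(C1)] There are elements $x_-,x_+$ and a homeomorphism $h:\Delta(x_-)\to\Delta(x_+)$ such that
$$g_k(z,a)\to(x_+,h\pi_{zx_-}a),$$
locally uniformly on the set of flags $(z,a)$ with $z$ opposite $x_-$. The same holds for $(g_k^{-1})$ with
$(x_+,x_-,h^{-1})$ in place of $(x_-,x_+,h)$.
\item[(C2)] There are flags $C_-,C_+$ such that $g_k^{\pm1}C\to C_\pm$, locally uniformly on the set of flags $C$
opposite $C_\mp$.
\end{itemize}
In case (C1) we write $g_k\to(x_-,x_+,h)$. We call $x_-$ or $C_-$ the \emph{repelling face}, and $x_+$ or $C_+$
the \emph{attracting face}. In the real projective plane, the matrices $\mathrm{diag}(k,1,1)$ satisfy (C1) and
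the matrices $\mathrm{diag}(k^2,k,1)$ satisfy (C2).

A group $\Gamma$ of automorphisms is a \emph{convergence group} if each sequence in $\Gamma$ has a convergent
subsequence. We do not require $\Gamma$ to be discrete. We denote by $\cH(x,y)$ the set of all $h$ such that
$g_k\to(x,y,h)$ for some sequence in $\Gamma$. In analogy with \cite{CE}, we say that $\Gamma$ satisfies the
\emph{duality condition} if $\pi_{xy}\in\cH(x,y)$ for all opposite $x$ and $y$.

A \emph{triple} is an ordered set of three distinct elements of a pencil. A \emph{frame} $(A,b,c)$ consists of a
numbered apartment $A=(x_i)_{i\in\Z/2n}$ and two elements $b\in\Delta(x_0)$ and $c\in\Delta(x_1)$ outside $A$. In
a projective plane a frame amounts to an ordered quadrangle. Triples and frames form locally compact spaces.

\subsection{Valuations and buildings at infinity}
A \emph{valuation} is a symmetric function $w$ on pairs of elements in a common pencil, with values in
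$[0,\infty]$, which satisfies the following axioms \cite{SM1}. For a numbered path or apartment $(x_i)$ we always
write $w_i=w(x_{i-1},x_{i+1})$.
\begin{itemize}
\item[(U1)] Each pencil contains a pair with $w(a,c)=0$.
\item[(U2)] $w(a,c)=\infty$ if and only if $a=c$.
\item[(U3)] $w(a,c)\ge\min\{w(a,b),w(b,c)\}$ within each pencil.
\item[(U4)] $\sum_{i=1}^{n-1}\sin(i\theta)\,w_i=\sum_{i=1}^{n-1}\sin(i\theta)\,w_{-i}$ on each numbered apartment.
\end{itemize}
It is \emph{discrete} if $n\in\{3,4,6\}$ and its sets of finite values on the pencils of the two types are
$\varepsilon\N$ and $2\varepsilon\cos\theta\,\N$, in some order. Up to these two scale factors this is the notion
of \cite{Mal89}, see \cite[Section 4]{SM1}. We shall use the following four known theorems.

\begin{theorem}[Struyve and Van Maldeghem \cite{SM2}]\label{svm}
A generalized polygon with a discrete valuation $w$ is the building at infinity of a two-dimensional affine
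building $X$, with respect to some system of apartments. After scaling the metric, there is a point
$\alpha\in X$ such that $w(a,c)$ is the length of the common part of the rays from $\alpha$ to $a$ and $c$. \qed
\end{theorem}

In this situation $\Delta(x)$ is a set of ends of the \emph{panel tree} of $x$. The Gromov product in that tree,
seen from $\alpha$, is $\sin\theta\cdot w$, see \cite[Corollary 3.2]{SM1}.

\begin{theorem}[Tits {\cite[Th\'eor\`eme 2]{Tit86}}]\label{tits}
Let $X$ be an affine building whose building at infinity is thick and irreducible. An automorphism of the latter
that induces isometries between the panel trees is induced by a unique isometry of $X$. \qed
\end{theorem}

\begin{theorem}[Carette and Dreesen \cite{CD}, based on \cite{CCMT}]\label{cd}
Let $H$ be a $\sigma$-compact, locally compact, non-compact group acting continuously, faithfully and
transitively on an infinite compact space $P$, and properly on its triples. Then $P$ is equivariantly
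homeomorphic to $\partial T$, where $H$ is a closed group of isometries of $T$, and either $T$ is a locally
finite tree, or $T$ is a symmetric space of rank $1$ and $H$ contains the identity component of its isometry
group. \qed
\end{theorem}

\begin{theorem}[Grundh\"ofer, Knarr and Kramer \cite{GKK}]\label{gkk}
A compact connected polygon with a flag-transitive automorphism group is the Moufang polygon of a simple Lie
group of real rank $2$. \qed
\end{theorem}

\subsection{Main Results}
A \emph{model space} is an irreducible symmetric space of non-compact type and rank 2, or a thick, irreducible,
locally finite affine building of dimension 2. Its full building at infinity is a compact polygon in the cone
topology.

\begin{Theorem}
Let $\Delta$ be an infinite compact generalized $n$-gon, $n\ge3$, and let $\Gamma$ be a convergence group of
$\Delta$ satisfying the duality condition. Then $n\in\{3,4,6\}$, the polygon $\Delta$ is topologically isomorphic
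to the building at infinity of a model space $X$, and the action of $\Gamma$ is induced by an isometric action
on $X$.
\end{Theorem}

\begin{Theorem}
Let $\Delta$ be an infinite compact generalized $n$-gon, $n\ge3$, and let $\Gamma$ be a convergence group of
$\Delta$ which fixes no element and is cocompact on frames. Then the conclusions of Main Result 1 hold, and
$\Gamma$ is cocompact on $X$. If $\Gamma$ is properly discontinuous on frames, then it is a uniform lattice of $X$.
\end{Theorem}

Conversely, each type-preserving uniform lattice of a model space satisfies the hypotheses of Main Result 2. We
recall this standard fact in Section~\ref{alg}.

\section{Proof of the main results}
Throughout, $\Delta$ is infinite and compact, and $\Gamma$ is a convergence group. This section contains the part
of the proof that is common to both kinds of model spaces. Its goal is Proposition~\ref{sines}.

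\subsection{Limits}
\begin{lemma}\label{limits}
\begin{itemize}
\item[$(i)$] If $h\in\cH(x,y)$, $h'\in\cH(x',y')$ and $y$ is opposite $x'$, then $h'\pi_{yx'}h\in\cH(x,y')$.
\item[$(ii)$] Let $h_j\in\cH(x,y)$, and let $\tau_j$ be triples in $\Delta(x)$. If both $\tau_j$ and $h_j\tau_j$
converge to triples, then a subsequence of $(h_j)$ converges uniformly to a member of $\cH(x,y)$.
\end{itemize}
\end{lemma}
\proof For $(i)$, multiply the two sequences term by term. For $(ii)$, choose $g_j\in\Gamma$ such that $g_j$ and
$g_j^{-1}$ are within $1/j$ of the two limit maps that (C1) attaches to $(x,y,h_j)$, on compact sets exhausting
their domains. We may assume that $(g_j)$ converges. If $z$ is opposite $x$, then $g_jz\to y$, and
$g_j\pi_{xz}\tau_j$ converges to a triple. The first fact excludes (C0).

Suppose that the repelling face contains an element $p$ whose type is not that of $x$. Let $p'$ be its other
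element, or any neighbour of $p$ in case (C1). Choose $z$ opposite both $x$ and $p'$. All neighbours of $z$ but
one are opposite $p$. Hence two members of $g_j\pi_{xz}\tau_j$ have the same limit, a contradiction. So
$g_j\to(x_-,x_+,h)$, where $x_-$ has the type of $x$. A common opposite of $x$ and $x_-$ shows that $x_+=y$, and
the inverses then show that $x_-=x$. Restricting $g_j$ to $\Delta(z)$, we see that $h_j\to h$ uniformly. \qed

Let $H_x$ be the closure of the group of even projectivities in the homeomorphism group of $\Delta(x)$.

\begin{lemma}\label{dual}
Suppose that $\pi_{xy}\in\cH(x,y)$ for all $x$ of one given type and all $y$ opposite $x$. Then the following
holds for the elements $x$ of that type.
\begin{itemize}
\item[$(i)$] Each even projectivity $\Delta(x)\to\Delta(x')$ is a uniform limit of restrictions of elements
$g_k\in\Gamma$ with $g_kx\to x'$. All $\Gamma$-orbits of flags are dense.
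\item[$(ii)$] The group $H_x$ acts properly on the triples of $\Delta(x)$.
\item[$(iii)$] Let $\Phi(x;y_1,\dots,y_r;a_1,\dots,a_s)$ be a continuous $\Gamma$-invariant function, defined
whenever the $y_j$ are opposite $x$ and the $a_i\in\Delta(x)$ are distinct. Then $\Phi$ does not depend on the
$y_j$.
\end{itemize}
\end{lemma}
\proof Fix $y$ opposite $x$. Taking inverses gives $\pi_{yx}\in\cH(y,x)$. Let $\varphi:\Delta(x)\to\Delta(x')$ be
even. By Lemma~\ref{limits}$(i)$ there is a sequence $g_k\to(y,x',\varphi\pi_{yx})$, and its restrictions to
$\Delta(x)$ tend to $\varphi$. With (P1) and (P2) this gives $(i)$. If $x'=x$, then also
$\pi_{xy}\varphi\in\cH(x,y)$, so $(ii)$ follows from Lemma~\ref{limits}$(ii)$.

For $(iii)$, let $g_k\to(x,y,\pi_{xy})$. Then $g_k^{-1}x\to x$, $g_k^{-1}a_i\to a_i$ and $g_ky_j\to y$. Now let
$k\to\infty$ in $\Phi(g_k^{-1}x;y_j;g_k^{-1}a_i)=\Phi(x;g_ky_j;a_i)$. \qed

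\subsection{Cocompactness implies duality}
In this subsection $\Gamma$ is cocompact on frames and fixes no element.

\begin{lemma}\label{conical}
There is a compact set $K$ of triples with the following property. For each element $x$ and each triple $\tau$
in $\Delta(x)$ there is a sequence $g_k\to(x,x_+,h)$ such that $h\tau\in K$, and such that $g_kx$ tends to an
element opposite $x_+$.
\end{lemma}
\proof Choose an apartment $A$ with $x_0=x$ and $\tau=(x_{-1},x_1,b)$, and frames $(A,b,c_k)$ with $c_k\to x_0$.
Move these into a fixed compact set $K_0$ of frames by elements $g_k$. We may assume that
$g_k(A,b,c_k)\to(A',b',c')\in K_0$ and that $(g_k)$ converges. As $c'\ne x'_0$, we are not in case (C0).

If the images $g_kB$ of an apartment $B$ converge to an apartment, then $B$ contains the repelling face. Indeed,
$B$ contains a face $F$ opposite the repelling face, and $g_kF$ tends to the attracting face. Let $F'$ be opposite
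$F$ in $B$. Then $\lim g_kF'$ is opposite the attracting face, so $F'=g_k^{-1}(g_kF')$ is the repelling face.

Apply this to the three apartments formed by the roots from $x_0$ to $x_n$ through the members of $\tau$. It
follows that the repelling face is $x_0$ or $x_n$. In the second case $g_kc_k$ and $g_kx_0$ would have the same
limit. So $g_k\to(x,x'_n,h)$, and $h\tau=\pi_{x'_0x'_n}(x'_{-1},x'_1,b')$ lies in a compact set that depends only
on $K_0$. \qed

\begin{lemma}\label{nonel}
For at least one of the two types the following holds. If $z$ has this type, then each element of the type
opposite to that of $z$ is opposite some member of $\Gamma z$.
\end{lemma}
\proof Let $\Lambda$ be a minimal non-empty closed invariant set of flags, viewed as a subgraph. We claim that it
contains a path of length $n$. Suppose not, and let $z_0,\dots,z_l$ be a longest path in $\Lambda$.

Let $(x,a)$ be a flag in $\Lambda$, where $a$ has the type of $z_{l-1}$. Assume that $\delta(a,z_0)\ge l+1$.
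Prolong the path beyond $z_0$ by $n-l-1$ steps, moving away from $a$ whenever the distance to $a$ is less than
$n$. We arrive at an element $b$ opposite $a$. One more step leads to an element $y$ opposite $x$, which is also
opposite $z_l$. Take $g_k\to(y,y_+,h)$ as in Lemma~\ref{conical}. The images of the root from $y$ to $z_l$ tend to
a root whose last flag is $(hb,y_+)$. The images of $(x,a)$ tend to $(y_+,h\pi_{xy}a)$, and $\pi_{xy}a\ne b$. So
$\Lambda$ contains a path of length $l+1$, a contradiction.

Hence all of $\Lambda$ lies within distance $l$ of $z_0$, and likewise of $z_l$. Let $Q$ be any path of length $l$
in $\Lambda$. Since $l<n$, the distance to $z_0$ has no local maximum in the interior of $Q$. So the midpoint of
$Q$ is within $l/2$ of $z_0$. It is also within $l/2$ of $z_l$, so it is the midpoint of $z_0,\dots,z_l$. This
midpoint is therefore fixed by $\Gamma$, and so is some element. This contradiction proves the claim.

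Let $p$ and $q$ be opposite elements of $\Lambda$. By (P1) and Lemma~\ref{conical}, the orbit closures of any two
elements of the same type meet. So each orbit closure contains all elements of $\Lambda$ of its type. Let $z$ and
$z'$ have the types of $p$ and $q$. Then $p\in\overline{\Gamma z}$ and $q\in\overline{\Gamma z'}$. As opposition
is open, $z'$ is opposite some member of $\Gamma z$. \qed

\begin{prop}\label{coco}
The group $\Gamma$ satisfies the duality condition.
\end{prop}
\proof Let $x$ have a type as in Lemma~\ref{nonel}, and let $y$ be opposite $x$. By Lemma~\ref{limits}$(i)$ the
set $S=\pi_{yx}\cH(x,y)$ is closed under composition. We show that it contains the identity.

Lemma~\ref{conical} applied to $y$ gives, after inversion, an element $z$ with $\cH(z,y)\ne\emptyset$. Then $z$ has
the type of $x$, and $\cH(z',y)\ne\emptyset$ for all $z'\in\Gamma z$. The triples of $K$ in pencils of the type of
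$\Delta(y)$ are covered by finitely many compact sets $K_i$, where $K_i$ only involves pencils of elements
opposite some $z_i\in\Gamma z$. Fix $h_i\in\cH(z_i,y)$. Given a triple $\tau$ in $\Delta(x)$, choose
$h\in\cH(x,x_+)$ and $i$ with $h\tau\in K_i$. Then $\pi_{yx}h_i\pi_{x_+z_i}h\in S$ maps $\tau$ into a compact set
$K'$ of triples that does not depend on $\tau$.

So there is a sequence of triples in $K'$, each of which is an image of every earlier one under $S$. We may
assume that it converges. By Lemma~\ref{limits}$(ii)$, some $s\in S$ fixes the limit. By the same lemma a
subsequence $(s^{m_j})$ of the powers of $s$ converges to a homeomorphism, and the identity
$\lim s^{m_{j+1}-m_j}$ belongs to $S$.

By Lemma~\ref{dual}$(i)$ all orbits of flags are now dense. Hence Lemma~\ref{nonel} holds for both types, and so
does the above argument. \qed

\subsection{Cross ratios on the pencils}
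From now on we only assume the duality condition. By Lemma~\ref{dual}$(ii)$, the group $H_x$ is locally compact
and second countable. It is not compact, by (P2). So $\Delta(x)=\partial T(x)$ as in Theorem~\ref{cd}. If $T(x)$
is a tree, we may assume that all valencies are at least 3 and that all edges have the same length. Let $u_0$ be
the Gromov product on $\partial T(x)$ with respect to a base point. We scale $T(x)$ such that $\exp(-u_0)$ has
Hausdorff dimension 1. The corresponding Hausdorff measure is finite and has full support \cite{Coo}.

For a function $F$ on ordered pairs of distinct elements of $\Delta(x)$, and for $\{a,c\}\cap\{b,d\}=\emptyset$,
we put
$$\CR F(a,c;b,d)=F(a,b)-F(c,b)-F(a,d)+F(c,d).$$
Two symmetric functions have the same cross ratio if and only if their difference has the form $f(a)+f(c)$. If
$h\in H_x$ fixes $a$ and $c$, then $\ell(h)=\CR u_0(a,c;hb,b)$ is its signed translation length towards $a$.

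\begin{lemma}\label{unique}
Let $F$ be continuous and let $\CR F$ be $H_x$-invariant. Then there is a $\lambda\in\R$ such that
$\CR(F-\lambda u_0)$ is bounded, and such that $\CR F(a,c;hb,b)=\lambda\ell(h)$ whenever $h\in H_x$ fixes $a$ and
$c$. If $F$ is symmetric, then $\CR F=\lambda\CR u_0$.
\end{lemma}
\proof The number $\CR F(a,c;hb,b)$ does not depend on $b$, and it defines a continuous homomorphism on the
stabilizer of $(a,c)$. As $\ell$ is a proper homomorphism, this is a multiple $\lambda\ell$. By (P2), $\lambda$
does not depend on $(a,c)$. Put $F'=F-\lambda u_0$. Then $\CR F'(a,c;b,d)$ does not change if the stabilizer moves
$b$ alone or $d$ alone. The stabilizer is cocompact on $\Delta(x)\setminus\{a,c\}$, so $\CR F'$ is bounded.

Let $F$ be symmetric. For fixed $b$, the function $F'(a,b)+F'(c,b)-F'(a,c)$ of $(a,c)$ is bounded, since changing
one variable changes it by a value of $\CR F'$. So there is exactly one symmetric function with cross ratio
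$\CR F'$ for which the supremum of this expression is 0 for all $b$. It is $H_x$-invariant, hence constant by
(P2). \qed

A perspectivity, or the restriction of an element of $\Gamma$ to a pencil, conjugates one group $H_x$ to another.
By Lemma~\ref{unique} it multiplies $\CR u_0$ by a constant, and this constant is 1 by our normalization of the
Hausdorff dimension.

A \emph{gauge} is a continuous symmetric function $u$ on the pairs of elements at distance 2 whose cross ratio on
each pencil is $\CR u_0$. Perspectivities and a partition of unity show that gauges exist. Two gauges differ on
$\Delta(x)$ by $f(x,a)+f(x,c)$, where $f$ is a continuous function on ordered flags. Setting $u(a,a)=\infty$
keeps $u$ continuous.

Fix a gauge $u$. For a map $\varphi$ between pencils that preserves cross ratios, define $D\varphi$ by
$$u(\varphi a,\varphi c)=u(a,c)+D\varphi(a)+D\varphi(c).$$
This is continuous in all data, and $D(\psi\varphi)(a)=D\psi(\varphi a)+D\varphi(a)$. If $\varphi\in H_x$ fixes
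$a$, then $D\varphi(a)$ does not depend on the gauge. If it also fixes $c$, then
$2D\varphi(a)=\ell(\varphi)=-2D\varphi(c)$. For $g\in\Gamma$ we write $D_xg$ when $\varphi=g|_{\Delta(x)}$.

\subsection{The weight sequence}
Let $y$ be opposite $x$, and write $\bar b=\pi_{xy}b$ for $b\in\Delta(x)$. If $a\in\Delta(x)\setminus\{b\}$, then
$a$ is opposite $\bar b$, and we put $F_y(a,b)=D\pi_{a\bar b}(x)$. If also $c\ne b$, then the projectivity
$\varphi=\pi_{\bar bc}\pi_{a\bar b}:\Delta(a)\to\Delta(c)$ maps $x$ to $x$ and $\pr_ay$ to $\pr_cy$. We put
$$m(a,c;b)=D\varphi(x)=F_y(a,b)-F_y(c,b).$$

\begin{lemma}\label{indep}
The number $m(a,c;b)$ does not depend on $y$. The cross ratios $\CR F_y$ are preserved by all even
projectivities.
\end{lemma}
\proof The values for $y_1$ and $y_2$ differ by $D(\varphi_2^{-1}\varphi_1)(x)$. This does not depend on the
gauge, so it is a continuous $\Gamma$-invariant function of $(x;y_1,y_2;a,b,c)$. It vanishes for $y_1=y_2$, hence
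always, by Lemma~\ref{dual}$(iii)$. For the same reason $\CR F_y(a,c;b,d)=m(a,c;b)-m(a,c;d)$ is continuous and
$\Gamma$-invariant. Now use Lemma~\ref{dual}$(i)$. \qed

So Lemma~\ref{unique} attaches to $F_y$ a number $\lambda_x$, which only depends on the type of $x$. Along a
numbered path $(x_i)$ we write $\lambda_i=\lambda_{x_i}$.

\begin{lemma}\label{cheb}
The numbers $\lambda_1$ and $\lambda_2$ are positive, and $\lambda_1\lambda_2=\cos^2\theta$. The solution of
\begin{equation}\label{rec}
s_{i-1}+s_{i+1}=2\lambda_is_i\qquad(0<i<n)
\end{equation}
with $s_0=0$ and $s_1=1$ is positive for $0<i<n$.
\end{lemma}
\proof Fix an apartment $A=(x_i)$ and a sequence $g_k\to(x_0,x_n,\pi_{x_0x_n})$. Let $A^k=(x_i^k)$ be the
apartment with $x^k_i=g_k^{-1}x_i$ for $i=-1,0,1$ and $x_n^k=x_n$. Both $A^k$ and $g_kA^k$ tend to $A$. Put
$t_i=D_{x_i^k}g_k(x_{i+1}^k)$, so that $D_{x_i^k}g_k(x_{i-1}^k)=-t_i+O(1)$ as $k\to\infty$. The numbers $t_0$ and
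$t_n$ are bounded, because $g_k^{-1}|_{\Delta(x_0)}$ and $g_k|_{\Delta(x_n)}$ tend to the identity.

Let $0<i<n$. Choose a root $x_0,\dots,x_i,a,\dots,z$ with $a\notin A$, and approximate it by roots
$x_0^k,\dots,x_i^k,a^k,\dots,z^k$. As $g_kx_1^k=x_1$ and $g_kz^k\to x_n$, we have $g_ka^k\to x_{i+1}$. Therefore
$$2t_i+O(1)=u(g_ka^k,g_kx^k_{i+1})-u(g_ka^k,g_kx^k_{i-1})\to\infty.$$

For $g\in\Gamma$ the chain rule gives $m(ga,gc;gb)-m(a,c;b)=D_cg(x)-D_ag(x)$. By Lemma~\ref{unique}, the
difference between $m(a,c;b)$ and $\lambda_x(u(a,b)-u(c,b))$ is bounded, uniformly in $b$, as long as the path
$(a,x,c)$ stays in a compact set. Taking $g=g_k$ and $(a,x,c)=(x_{i+1}^k,x_i^k,x_{i-1}^k)$, we obtain
$$2\lambda_it_i=t_{i-1}+t_{i+1}+O(1).$$
So $t_i/t_1\to s_i$, where $s_i\ge0$ and $s_n=0$. If $s_i=0$ for some $0<i<n$, then both its neighbours vanish,
and (\ref{rec}) leads to $s_1=0$. Hence $s_i>0$ for $0<i<n$, and (\ref{rec}) for $i=1,2$ shows that
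$\lambda_1,\lambda_2>0$. Finally, $(\sqrt{\lambda_i}s_i)_{0<i<n}$ is a positive eigenvector of the adjacency
matrix of a path with $n-1$ vertices, with eigenvalue $2\sqrt{\lambda_1\lambda_2}$. By the Perron--Frobenius
theorem this eigenvalue is $2\cos\theta$. \qed

Our next aim is to remove the bounded error in Lemma~\ref{unique}. This needs an argument, since the boundary of
a complex hyperbolic space carries a non-zero bounded cross ratio that is invariant under the holomorphic
isometries. We first record how $m$ behaves under two successive perspectivities.

\begin{lemma}\label{transport}
Let $x$ and $x'$ be opposite $y$. Let $(a,b,c)$ be a triple in $\Delta(x)$, with images
$(\bar a,\bar b,\bar c)$ in $\Delta(y)$ and then $(a',b',c')$ in $\Delta(x')$. Put
$\psi_a=\pi_{\bar ca'}\pi_{a\bar c}$ and
$$\Theta_a=u(x',\pr_{a'}y)-u(x,\pr_ay)-D\psi_a(\pr_ay),$$
and define $\psi_c$ and $\Theta_c$ by interchanging $a$ and $c$. Then
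$$m(a',c';b')-m(a,c;b)=\Theta_c-\Theta_a.$$
If $\psi_ax=x'$, then $\Theta_a=D\psi_a(x)$.
\end{lemma}
\proof The last claim holds because $\psi_a$ maps $\pr_ay$ to $\pr_{a'}y$. With $\varphi$ as above we have
$m(a,c;b)=u(x,\pr_cy)-u(x,\pr_ay)-D\varphi(\pr_ay)$, and
$D\varphi(\pr_ay)=F_x(\bar b,\bar c)-F_x(\bar b,\bar a)$. The same holds with primes. By Lemma~\ref{indep} for the
pencil $\Delta(y)$, the difference $F_{x'}(p,q)-F_x(p,q)$ does not depend on $p$. It equals $D\psi_a(\pr_ay)$ for
$(p,q)=(\bar c,\bar a)$, and $D\psi_c(\pr_cy)$ for $(p,q)=(\bar a,\bar c)$. The formula follows. \qed

\begin{lemma}\label{exact}
There is a continuous function $\rho$ on ordered flags such that, on each pencil $\Delta(x)$,
$$m(a,c;b)=\lambda_x\big(u(a,b)-u(c,b)\big)+\rho(x,a)-\rho(x,c).$$
\end{lemma}
\proof Let $(a,c,e)$ be a triple in $\Delta(x)$ and let $y$ be opposite $x$. Denote by $(a_i)$, $(c_i)$ and
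$(e_i)$ the roots from $x$ to $y$ through $a$, $c$ and $e$. For $0<i<n$, let $\psi_i\in H_{a_i}$ be the product of
the perspectivities along
$$a_i\to c_{n-i}\to e_i\to a_{n-i}\to c_i\to e_{n-i}\to a_i.$$
Each factor preserves the directions towards $x$ and towards $y$. Put $r_i=D\psi_i(a_{i+1})=-D\psi_i(a_{i-1})$ and
$r_0=r_n=0$. We show that all $r_i$ vanish.

\emph{Step 1: the $r_i$ satisfy (\ref{rec}).} Let $b$ be a third neighbour of $a_i$. Apply Lemma~\ref{transport}
to the three consecutive pairs of factors of $\psi_i$, starting with $m(a_{i+1},a_{i-1};b)$, and add the results.
The left-hand sides add up to
$$m(a_{i+1},a_{i-1};\psi_ib)-m(a_{i+1},a_{i-1};b)=2\lambda_ir_i,$$
by Lemma~\ref{unique}. If $i>1$, then the last claim of Lemma~\ref{transport} applies to the three terms
$\Theta_c$, and their sum is $D\psi_{i-1}(a_i)=r_{i-1}$. If $i=1$, then each map $\psi_c$ is the identity of
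$\Delta(x)$. The three terms are then $u(e,c)-u(a,c)$, $u(c,a)-u(e,a)$ and $u(a,e)-u(c,e)$, with sum $0=r_0$. In
the same way the terms $\Theta_a$ add up to $-r_{i+1}$.

\emph{Step 2: the $r_i$ have sum zero.} Give each pencil $\Delta(z)$ the one-dimensional Hausdorff measure $\mu_z$
of $\exp(-u)$. A perspectivity $\pi_{zz'}$ pulls $\mu_{z'}$ back to $\exp(-2D\pi_{zz'})\mu_z$. We now let $y$ vary
over all elements opposite $x$. By (P1), for each $j\in\{1,\dots,n\}$ these elements are parametrized by the
paths
$$a_j,\dots,a_2,a,x,c,c_2,\dots,c_{n+1-j}.$$
Choosing the free elements one after the other with the measures $\mu_z$ defines a measure $\nu_j$ of full
support. Passing from $j=i+1$ to $j=i$ replaces the last coordinate $a_{i+1}$ by
$c_{n+1-i}=\pi_{a_ic_{n-i}}(a_{i+1})$ and keeps all the others. By Fubini's theorem,
$$\nu_1=\exp(-2J(a,c))\,\nu_n,\qquad J(a,c)=\sum_{i=1}^{n-1}D\pi_{a_ic_{n-i}}(a_{i+1}).$$
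The measure $\nu_n$ only depends on $a$, and $\nu_1$ is the same measure for $c$. Hence
$J(a,c)+J(c,e)+J(e,a)$ vanishes for almost all $y$, and by continuity for all $y$. The sum of the $r_i$ is twice
this expression.

By Step 1 we have $r_i=r_1s_i$, with $s_i$ as in Lemma~\ref{cheb}. So Step 2 gives $r_1=0$, that is,
$$m(a,e;c)+m(e,c;a)+m(c,a;e)=D\psi_1(x)=0.$$
This says that $F_y(a,c)-F_y(c,a)=\eta(a)-\eta(c)$ for a continuous function $\eta$ on $\Delta(x)$. So
$F_y(a,c)+\eta(c)$ is symmetric, and $\CR F_y=\lambda_x\CR u$ by Lemma~\ref{unique}. Hence
$m(a,c;b)-\lambda_x(u(a,b)-u(c,b))$ does not depend on $b$. It is a continuous cocycle in $(a,c)$, and averaging
it over $c$ with respect to $\mu_x$ gives $\rho(x,a)$. \qed

For a function $v$ on pairs at distance 2 and a function $\beta:V\to\R$, we put
$$v^\beta(a,c)=v(a,c)+\beta(a)+\beta(c)-2\cos\theta\,\beta(x)\qquad(a,c\in\Delta(x)).$$
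Let $\zeta$ be the complex number of modulus 1 and argument $\theta$.

\begin{prop}\label{sines}
There is a gauge $u$ such that the function $v$ which equals $\sqrt{\lambda_x}\,u$ on each pencil $\Delta(x)$ has
the following properties.
\begin{itemize}
\item[$(i)$] For each $g\in\Gamma$ there is a unique continuous function $\beta_g$ with $v\circ g=v^{\beta_g}$.
\item[$(ii)$] On each numbered apartment, $\sum_{i\in\Z/2n}\zeta^iv_i=0$. The same holds for every $v^\beta$.
\end{itemize}
\end{prop}
\proof Adding $f(x,a)+f(x,c)$ to the gauge subtracts $f(a,x)+\lambda_xf(x,a)$ from $\rho(x,a)$. On each flag we
thus have two linear expressions in $f(x,a)$ and $f(a,x)$, which are independent because
$\lambda_1\lambda_2\ne1$. So some gauge $u$ satisfies Lemma~\ref{exact} with $\rho=0$. Another gauge does so if
and only if $f(a,x)+\lambda_xf(x,a)$ only depends on $x$, that is, $f(x,a)=\eta(a)-\lambda_a\eta(x)$ for a
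continuous function $\eta$. This replaces $v$ by $v^\beta$, where $\beta(a)=\sqrt{\lambda_x}\,\eta(a)$. In
particular this applies to $u\circ g$. If $v^\beta=v$, then $\beta(a)=\cos\theta\,\beta(x)$ on all ordered flags,
so $\beta=0$. This proves $(i)$.

Let $Z$ be the sum in $(ii)$. It is the same for $v$ and $v^\beta$, since $\zeta+\zeta^{-1}=2\cos\theta$. So it is
a continuous $\Gamma$-invariant function of the apartment. By Lemma~\ref{dual}$(iii)$ it only depends on
$(x_{i-1},x_i,x_{i+1})$, for each $i$. Comparing two consecutive values of $i$, we see that it only depends on
$(x_i,x_{i+1})$, then that it only depends on $x_i$, and finally that it only depends on the type of $x_0$.
Shifting the numbering by two steps multiplies $Z$ by $\zeta^2\ne1$. Hence $Z=0$. \qed

The imaginary part of $(ii)$ is the axiom (U4). It allows us to define, for opposite $x$ and $y$,
$$\<x,y\>=\frac1{\sin\theta}\sum_{i=1}^{n-1}\sin(i\theta)\,v_i,$$
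computed along any root from $x$ to $y$. Passing to $v^\beta$ adds $\beta(x)+\beta(y)$. We put $\<x,y\>=\infty$
for non-opposite pairs of the same types. This is a continuous extension, because a limit of roots with
non-opposite ends backtracks, and $v$ is bounded below. The real part of $(ii)$ reads
\begin{equation}\label{real}
v(a,c)=v(\bar a,\bar c)-q_a-q_c,\qquad q_a=\sum_{i=1}^{n-1}\cos(i\theta)\,v_i,
\end{equation}
where $a,c\in\Delta(x)$, and $q_a$ is computed along the root from $x$ to $y$ through $a$. Moreover, for
$y'\in\Delta(y)$, expanding $\sin((i-1)\theta)$ along the path $a,\dots,\bar a,y,y'$ gives
\begin{equation}\label{shift}
\<a,y'\>=\cos\theta\,\<x,y\>+v(\bar a,y')-q_a.
\end{equation}
Both formulae also hold for every $v^\beta$.

\section{The discrete case}\label{discrete}
In this section we prove Main Result 1 when some $T(a)$ is a tree.

\begin{lemma}\label{cryst}
All $T(x)$ are trees, and $n\in\{3,4,6\}$. If $\varepsilon_x$ is the edge length of $T(x)$, then the two numbers
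$\sqrt{\lambda_x}\,\varepsilon_x$ have ratio $2\cos\theta$, in some order.
\end{lemma}
\proof Let $a\in\Delta(x)$. By Lemma~\ref{exact}, we have $\lambda_x\CR u(a,c;b,d)=m(a,c;b)-m(a,c;d)$. This is
half the translation length of a member of $H_a$. So $2\lambda_x\CR u$ takes its values in $\varepsilon_a\Z$, and
$T(x)$ is a tree. Now $2\lambda_x\varepsilon_x/\varepsilon_a$ and $2\lambda_a\varepsilon_a/\varepsilon_x$ are
positive integers with product $4\cos^2\theta<4$. So the product is 1, 2 or 3, and one of the factors is 1. Both
remaining claims follow. \qed

\begin{prop}\label{val}
There is a bounded function $\beta$ such that $w=v^\beta$ is a discrete valuation.
\end{prop}
\proof Fix a frame $(A,b,c)$. The symmetric operator
$(\beta_i)\mapsto(\beta_{i-1}+\beta_{i+1}-2\cos\theta\,\beta_i)$ on $\R^{\Z/2n}$ has its kernel spanned by
$(\cos i\theta)$ and $(\sin i\theta)$. By Proposition~\ref{sines}$(ii)$ we can therefore choose $\beta$ on $A$
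such that $w_i=0$ for all $i$. Adding a member of the kernel, we can also arrange that $w(x_{-1},b)=w(x_1,b)$ and
$w(x_0,c)=w(x_2,c)$. These conditions only involve the values of $\beta$ on $A$. We now put
$$\beta(z)=\max\{-\<z,y\>-\beta(y): y\in A\mbox{ opposite }z\}.$$
This agrees with the values chosen on $A$. It is continuous, hence bounded. In the rest of the proof
$\<\cdot,\cdot\>$ and $q_a$ refer to $w$, so that $\min_{y\in A}\<z,y\>=0$ for each $z$.

We claim that $w\ge0$. Let $a,e\in\Delta(x)$. Choose $y\in A$ with $\<x,y\>=0$, and let $y',y''$ be its neighbours
in $A$. By (\ref{shift}), the number $q_a$ is at most $w(\bar a,y')$ and at most $w(\bar a,y'')$, and similarly
for $q_e$. The four point condition for the ends of a tree only involves the cross ratio. As $w(y',y'')=0$, it
gives
$$w(\bar a,\bar e)\ge\min\{w(\bar a,y')+w(\bar e,y''),\ w(\bar a,y'')+w(\bar e,y')\}\ge q_a+q_e.$$
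The claim now follows from (\ref{real}).

Let $(x,e)$ be a flag, and choose $y$ with $\<e,y\>=0$. Then $w$ vanishes along the root from $e$ to $y$ through
$x$. So we obtain:
\begin{itemize}
\item[$(*)$] for each $e\in\Delta(x)$ there is a $d\in\Delta(x)$ with $w(e,d)=0$.
\end{itemize}
This implies (U1). The four point condition for $a,a',e,d$ then gives $w(a,a')\ge\min\{w(a,e),w(a',e)\}$, which
is (U3). The axioms (U2) and (U4) are already known.

Call $x$ \emph{special} if $w$ vanishes on all pairs of some triple in $\Delta(x)$. By (U3), the elements $x_0$
and $x_1$ are special. If $\<x,y\>=0$, then $\pi_{xy}$ preserves $w$ by (\ref{real}), so $x$ is special if and
only if $y$ is. Now let $x$ be special and $a,a'\in\Delta(x)$. Choose $d\in\Delta(x)$ with $w(a,d)=w(a',d)=0$.
Using $(*)$, prolong $x,d$ to a path of length $n-1$ along which $w$ vanishes. Its end $z$ satisfies
$\<a,z\>=\<a',z\>=0$. So $a$ is special if and only if $a'$ is. Starting from the flag $(x_0,x_1)$, we conclude
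that all elements are special.

Finally, compare $w$ on $\Delta(x)$ with $\sqrt{\lambda_x}$ times the Gromov product at the centre of a triple as
above. The difference is $f(a)+f(e)$, where $f$ vanishes on the triple. For both functions, the minimum of the
values between a given element and the members of the triple is 0. So $f=0$, and the finite values of $w$ on
$\Delta(x)$ form the set $\sqrt{\lambda_x}\,\varepsilon_x\N$. By Lemma~\ref{cryst}, $w$ is discrete. \qed

Let $X$ and $\alpha$ be given by Theorem~\ref{svm}. Up to scale, the panel trees of $X$ are the trees $T(x)$, so
$X$ is thick and locally finite. The group $\Gamma$ preserves $\CR w$, and hence acts on $X$ by
Theorem~\ref{tits}.

It remains to compare the topologies. Since $\beta$ is bounded, $w(a,c)$ is uniformly large when $a$ and $c$ are
close. The sectors from $\alpha$ to the flags $(x,a)$ and $(x,c)$ then agree on a large ball around $\alpha$. By
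Lemma~\ref{small}$(ii)$, the inclusion of the flag space of $\Delta$ into the space of all chambers at infinity of
$X$ is therefore continuous. Its image is compact. It is also dense, as each point of $X$ lies in a sector from
$\alpha$ to a flag of $\Delta$. So the inclusion is a homeomorphism, and Main Result 1 is proved in this case.

\section{Algebraization and examples}\label{alg}
We now assume that all $T(x)$ are symmetric spaces. Then the pencils are spheres and $\Delta$ is connected. We
construct a linear representation of $\Gamma$, and use its Zariski closure to show that $\Delta$ is
flag-transitive.

\begin{lemma}\label{linear}
For $i=1,2$ there are a finite-dimensional real representation $M_i$ of $\Gamma$ and a continuous equivariant
injection $V_i\to\PP(M_i)$.
\end{lemma}
\proof Let $x$ range over the elements with $\Delta(x)\subseteq V_i$. There is a $\kappa>0$ such that the kernel
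$\exp(-\kappa v)$ on $\Delta(x)$ has finite rank. Indeed, up to factors depending on one variable, it is the
kernel $|(a,c)|^2$ on the isotropic lines of a Lorentzian form over $\R$, $\mathbb{C}$ or $\mathbb{H}$, or the
trace form of the exceptional Jordan algebra. So the functions $\exp(-\kappa v(\cdot,c))$, with $c\in\Delta(x)$,
span a finite-dimensional space $E_x$. Let $E$ be the Banach space of all continuous functions on $V_i$ whose
restriction to each $\Delta(x)$ lies in $E_x$.

If $y$ is opposite $x$, then by (\ref{real}) the space $E_x$ consists of the functions
$a\mapsto\exp(\kappa q_a)f(\bar a)$, where $f$ runs over a finite-dimensional space that only depends on $y$. By
compactness, the unit ball of $E$ is therefore uniformly equicontinuous along pencils. By
Lemma~\ref{small}$(ii)$ it is equicontinuous on $V_i$. So it is compact, and $E$ has finite dimension.

By Proposition~\ref{sines}$(i)$, the formula $f\mapsto\exp(\kappa\beta_g)\,(f\circ g)$ defines a right action of
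$\Gamma$ on $E$. Let $z$ have the type opposite to that of $V_i$. Then the continuous function
$f_z=\exp(-\kappa\<\cdot,z\>)$ belongs to $E$. Indeed, on $\Delta(x)$ it is a multiple of
$\exp(-\kappa v(\cdot,\pr_xz))$ if $\delta(x,z)=n-1$, and it is zero otherwise. For distinct $a,a'\in V_i$ there
is a $z$ opposite $a$ but not opposite $a'$, so that $f_z(a)\ne0=f_z(a')$. Hence evaluation gives the required
injection, with $M_i=E^*$. \qed

Let $G$ be the group of real points of the Zariski closure of $\Gamma$ in
$\mathrm{GL}(M_1)\times\mathrm{GL}(M_2)$. A \emph{realization} of $V_1$, $V_2$ or the flag space is a continuous
$\Gamma$-equivariant map $\sigma$ from that space to $\PP(M)$, where $M$ is a rational $G$-module. Tensor products
of realizations are realizations. The image of a realization lies in a single $G$-orbit, because $\Gamma$-orbits
are dense by Lemma~\ref{dual}$(i)$, and $G$-orbits are locally closed.

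\begin{lemma}\label{chow}
Let $\sigma$ be an injective realization of $V_i$. Then there is a realization $\sigma'$ of $V_{3-i}$ such that,
for $g\in G$, the equality $g\sigma'(x)=\sigma'(x')$ implies $g\sigma(\Delta(x))=\sigma(\Delta(x'))$.
\end{lemma}
\proof Let $W_x\subseteq M$ be the span of $\sigma(\Delta(x))$. The set where its dimension is maximal is open and
invariant, so this dimension is a constant $N$. Each non-empty open set $U\subseteq\Delta(x)$ already spans $W_x$.
Indeed, for a suitable hyperbolic $h\in H_x$ the set $\sigma(hU)$ contains $N$ independent points. By
Lemma~\ref{dual}$(i)$ the same is true of $\sigma(gU)=g\sigma(U)$ for some $g\in\Gamma$.

Let $\varphi:\Delta(x)\to\Delta(x')$ be an even projectivity or a member of $H_x$. Write it as a limit of
restrictions of elements $g_k\in\Gamma$. After scaling and passing to a subsequence, the maps $g_k|_{W_x}$ tend to
a linear map $L\ne0$. We have $L\sigma(a)=\sigma(\varphi a)$ on the non-empty open set where the left-hand side is
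defined. So $L$ has rank $N$, and it is an isomorphism $W_x\to W_{x'}$ inducing $\varphi$. It is unique up to a
scalar, as $\Delta(x)$ is connected. We obtain a homomorphism $H_x\to\mathrm{PGL}(W_x)$, which is continuous by
the same limit argument.

A maximal compact subgroup of $H_x$ is transitive on $\Delta(x)$. So $\sigma(\Delta(x))$ is an orbit of a compact
linear group, and hence a real algebraic set. These sets are projectively equivalent, so they are all cut out by
forms of one degree $d$. Let $W'_x$ be the span of $\sigma^{\otimes d}(\Delta(x))$. A point $p$ lies in
$\sigma(\Delta(x))$ if and only if $p^{\otimes d}$ lies in $W'_x$. The dimension of $W'_x$ is constant, by the
first paragraph, so $W'_x$ depends continuously on $x$. Its Pl\"ucker coordinates define $\sigma'(x)$. \qed

For $i=1,2$, fix an element of $V_i$. Choose an injective realization $\sigma_i$ of $V_i$ for which the stabilizer
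in $G$ of the image of this element is minimal. This is possible, as stabilizers are Zariski closed. For any other
realization $\sigma'$ of $V_i$, the product $\sigma_i\otimes\sigma'$ gives the same stabilizer, and its image lies
in one orbit. So $g\sigma_i(x)=\sigma_i(x')$ implies $g\sigma'(x)=\sigma'(x')$. By Lemma~\ref{chow} it implies
$$g\sigma_{3-i}(\Delta(x))=\sigma_{3-i}(\Delta(x')).$$
Repeating this along the graph, for $g$ and for $g^{-1}$, we see that such a $g$ induces an automorphism of
$\Delta$. The image of the realization $\sigma_1\otimes\sigma_2$ of the flag space lies in one $G$-orbit. Hence
$\Delta$ is flag-transitive.

By Theorem~\ref{gkk}, $\Delta$ is the building at infinity of an irreducible symmetric space $X$ of rank 2, and
$n\in\{3,4,6\}$. Each automorphism of $\Delta$ normalizes the simple Lie group generated by the root elations, and
so acts on $X$ as an isometry. This completes the proof of Main Result 1.

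We finally deduce Main Result 2. By Proposition~\ref{coco}, Main Result 1 applies. A frame $(A,b,c)$ has a
\emph{centre} in $X$, defined as follows. The union of the geodesics from $x_0$ to $x_n$ is a product $T\times\R$,
where $T$ has rank 1. It contains the flat with boundary $A$ in the form $\gamma\times\R$, for a geodesic $\gamma$
of $T$. The foot of $b\in\partial T$ on $\gamma$ singles out a line in this flat. In the same way $c$ singles out a
line in another direction, and the centre is the intersection of the two lines. The centre map is continuous,
proper and equivariant, and each point of $X$ is at bounded distance from its image. So $\Gamma$ is cocompact on
$X$, and it is properly discontinuous on $X$ if it is so on frames. This completes the proof of Main Result 2.

EXAMPLES. We recall why a type-preserving group $\Gamma$ of isometries of a model space $X$ is a convergence group.
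This was not used above. Fix a point $o\in X$, a special vertex if $X$ is a building. The point $g_k^{-1}o$ lies in
a sector with source $o$. After passing to a subsequence, these sectors converge, as do those containing $g_ko$,
and the distance from $g_k^{-1}o$ to each of the two sides is bounded or tends to infinity. If both distances are
bounded, we obtain (C0) for a subsequence. If neither is, we obtain (C2). If exactly one is, then the limits of the
nearby sides define $x_-$ and $x_+$. For $z$ opposite $x_-$, the isometries $T(z)\to T(g_kz)$ then move the base
points given by $o$ by a bounded amount, and a limit of them gives (C1). A uniform lattice fixes no point at
infinity, and the centre map shows that it is cocompact on frames. So the properly discontinuous groups in Main
Result 2 are exactly the type-preserving uniform lattices of model spaces.

We have not decided whether the convergence property in Main Result 2 can be replaced by proper discontinuity on
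frames alone. In the present proof it is needed for Lemma~\ref{limits}$(ii)$ in particular.

\end{document}
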